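\documentclass[a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{tikz-cd}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{example}[theorem]{Example}
\newtheorem{warning}[theorem]{Warning}
\newtheorem{recollection}[theorem]{Recollection}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{construction}[theorem]{Construction}

\numberwithin{equation}{section}

\newcommand{\BP}{\mathrm{BP}}
\newcommand{\rBP}{\widetilde{\mathrm{BP}}}
\newcommand{\BPn}[1]{\BP\langle #1 \rangle}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\Z}{\mathbb{Z}}
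\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\II}{\mathbb{I}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\Hsf}{\mathsf{H}}
\newcommand{\Psf}{\mathsf{P}}
\newcommand{\Vsf}{\mathsf{V}}
\newcommand{\Ksf}{\mathsf{K}}
\newcommand{\Xsf}{\mathsf{X}}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\tfib}{tfib}

\begin{document}

\title{Quivers and the Johnson question}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a nonzero class in the $n$-th Brown--Peterson homology group of a space is never $v_n$-torsion, answering a question of D.~C.~Johnson at every prime. More precisely, the annihilator of such a class is contained in the ideal $(p, v_1, \ldots, v_{n-1})$, and the class is detected by Johnson--Wilson theory of height $n$. The bound is sharp, and it contains the Conner--Floyd conjecture as a special case. The proof detects the class in a cubical diagram of Wilson spaces and studies the homology of this diagram as a quiver representation. An appendix supplies the algebraic input, a dimension count for homomorphisms of formal groups.
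\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
\label{sec:intro}

The homology of a space is more constrained than that of a spectrum. In mod $p$ homology, the constraint is the instability condition on Steenrod operations. In Brown--Peterson homology, whose coefficient ring is
\[
\BP_* = \Z_{(p)}[v_1, v_2, \ldots], \qquad |v_j| = 2p^j - 2,
\]
one expects instability to be visible already in the module structure, as a limit on the torsion which a class of low degree can support. For spectra there is no such limit, since the generator of $\BP_0(\mathrm{H}\F_p)$ is killed by every $v_j$.

The basic example is the toral class in $\BP_n((B\Z/p)^n)$, the image of the fundamental class of the $n$-torus. Conner and Floyd \cite{CF} showed, in the language of bordism, that it is killed by the ideal
\[
I_n = (p, v_1, \ldots, v_{n-1}),
\]
and conjectured that this is its whole annihilator. The conjecture was proved by Ravenel and Wilson through their calculation of the Morava $K$-theory of Eilenberg--MacLane spaces \cite{RW80}; see also the work of Mitchell \cite{Mitchell} and of Johnson and Wilson \cite{JW85}. Johnson asked whether this example is extremal among all spaces.

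\begin{question}[Johnson]
\label{q:johnson}
Let $X$ be a space and let $x \in \BP_n(X)$ be nonzero. Is $v_n^k x$ nonzero for every $k$?
\end{question}

The question is recorded in Wilson's lectures \cite{Sampler} and in Hovey's problem list \cite{Hovey}, and it is one of the motivations for the work of Boardman, Johnson and Wilson on unstable operations \cite{BJW}. The answer is known to be positive when $x$ is detected in ordinary homology, as one can then map $X$ to an Eilenberg--MacLane space and appeal to \cite{RW80}. To our knowledge, the general case has remained open. One difficulty is that the theory of unstable operations, like Wilson's splitting theorem \cite{Wilson2}, concerns cohomology. It is observed in \cite{BJW} that duality relates the numerical bounds in cohomology to the one in Question \ref{q:johnson}, but the passage between the two is a spectral sequence over which one has little control.

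We answer the question affirmatively, for all primes and all $n \geq 0$.

\begin{theorem}[\ref{thm:johnson}]
\label{thm:intro-main}
Let $X$ be a space and let $x \in \BP_n(X)$ be nonzero. Then the annihilator of $x$ is contained in $I_n$. In particular, $v_n^k x \neq 0$ for every $k$.
\end{theorem}

The toral class shows that $I_n$ cannot be replaced by a smaller ideal. Our argument does not use the Conner--Floyd conjecture, and so gives another proof of it.

\subsection{An unstable Adams condition}

Any nonzero homology class is detected by a map from $X$ to a Brown--Comenetz dual. By itself this says nothing about the annihilator, as the homology of the target is all torsion. One would like to factor the map through a spectrum with flat homology, as in the condition of Adams \cite[III.13.3]{Adams}, but this is impossible as soon as $x$ is $p$-torsion.

Our way around this has a parallel in the work of Burklund and Pstr\k{a}gowski on the Adams spectral sequence \cite{BuPs}. Their remedy for a failure of flatness has two parts. The first is to allow a larger class of modules in the Adams condition. The second is to record homology as a representation of a quiver, where projectivity can hold even though it fails for the module one started with. Both parts have analogues in our unstable setting, although we will not need the theorems of \cite{BuPs} themselves. The larger class is the following one, where $v_0 = p$.

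\begin{definition}
\label{def:nflat}
A graded $\BP_*$-module $L$ is \emph{$n$-regular} if $v_j$ acts injectively on $L/I_jL$ for $0 \leq j < n$. A graded $\BP_*$-module $M$ is \emph{$n$-flat} if
\[
\Tor_s^{\BP_*}(L, M) = 0
\]
for all $s > 0$ and all $n$-regular $L$.
\end{definition}

Thus $0$-flat means flat, and $\BP_*/I_j$ is $n$-flat for $j \leq n$. The annihilator of a nonzero homogeneous element of an $n$-flat module lies in $I_n$, so that Theorem \ref{thm:intro-main} follows from the next result.

\begin{theorem}[\ref{thm:embedding}]
\label{thm:intro-embedding}
For every finite complex $X$ and every $n \geq 0$ there is a map of spectra $\Sigma^\infty_+ X \to Z$ which is injective on $\BP$-homology in degrees at most $n$ and for which $\BP_*(Z)$ is $n$-flat.
\end{theorem}

\subsection{Cubes of Wilson spaces}

The relevant quiver is the $n$-dimensional cube. A class of degree $n$ is detected by a map to a shift of a finite quotient
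\[
A = \BP/(v_0^{a_0}, v_1^{a_1}, v_2^{a_2}, \ldots).
\]
We write this shift as the total fibre of a cube of spectra with torsion-free homotopy groups, whose edges are powers of $v_0, \ldots, v_{n-1}$. Because $X$ is a space, the detecting map lifts to the corresponding cube of infinite loop spaces. The initial vertex lies exactly at the end of the range of Wilson's splitting theorem, so that all of these spaces have free homology.

It remains to show that the total complex of the homology of this cube is a resolution. The homology of each vertex is filtered by divided powers of its primitives, and divided powers do not preserve acyclicity. They do preserve projective representations of the cube. The main point of the proof is that, after base change to a field of height $h$, the primitives are projective in the directions $v_h, \ldots, v_{n-1}$. Through the Hopf ring of Ravenel and Wilson \cite{RW77}, this becomes a statement about homomorphisms of formal groups.

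\subsection{Further consequences}

Theorem \ref{thm:intro-embedding} also gives the following refinements of Theorem \ref{thm:intro-main}.

\begin{enumerate}
\item[(\ref{cor:En})] For every space $X$, the map $\BP_n(X) \to E(n)_n(X)$ to Johnson--Wilson homology is injective.
\item[(\ref{cor:MU})] If $x \in \MU_n(X)$ is nonzero after localization at $p$, then its annihilator lies in the invariant prime ideal $I(p,n) \subseteq \MU_*$.
\end{enumerate}

\subsection*{An outline of the paper}

In \S\ref{sec:cubes} we discuss representations of the cube and give a criterion for $n$-flatness. In \S\ref{sec:wilson} we describe the homology of the infinite loop spaces of quotients of $\BP$. In \S\ref{sec:johnson} we assemble these spaces into a cube and prove the results above. Appendix \ref{sec:appendix} contains the dimension count and uses no topology.

\subsection*{Notations and conventions}

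We fix a prime $p$, which may be $2$.

\begin{enumerate}
\item The $v_j$ are the Hazewinkel generators. We set $v_0 = p$, $|v_0| = 0$ and $I_0 = 0$. Tensor products of $\BP_*$-modules are taken over $\BP_*$.
\item We write $\kappa_0 = \Q$, made into an ungraded $\BP_*$-algebra by $v_j \mapsto 0$ for $j \geq 1$. For $h \geq 1$ we write $\kappa_h = \F_p$, with $v_h \mapsto 1$ and $v_j \mapsto 0$ for $j \neq h$.
\item A chain complex is \emph{acyclic} if its homology vanishes in positive degrees.
\item Diagrams of spaces and spectra are homotopy coherent. We use the $\mathbb{E}_4$-structure on $\BP$ \cite{BM} to form tensor products of $\BP$-modules. It makes their homotopy category symmetric monoidal.
\item The Brown--Comenetz dual \cite{BC} of a spectrum $A$ is denoted by $\II A$, so that $[Y, \Sigma^n \II A] \cong \Hom(A_n(Y), \Q/\Z)$ naturally in the spectrum $Y$.
\end{enumerate}

\section{Representations of the cube}
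\label{sec:cubes}

This section contains the homological algebra used in the proof. We first work over a field, and then explain how to pass from the fields $\kappa_h$ to $\BP_*$.

\subsection{Projective representations}

\begin{definition}
Let $S$ be a finite set. A \emph{representation of the $S$-cube} over a ring $R$ is a functor $\Vsf$ from the poset of subsets of $S$ to $R$-modules. Its \emph{total complex} has terms
\[
\Tot(\Vsf)_s = \bigoplus_{|S \smallsetminus T| = s} \Vsf(T),
\]
with differential the usual signed sum of the edges. For $U \subseteq S$, we write $\Vsf|_U$ for the restriction of $\Vsf$ to the subsets of $U$, a representation of the $U$-cube.
\end{definition}

\begin{lemma}
\label{lem:projective}
For a representation $\Vsf$ of the $S$-cube over a field $\kappa$, the following are equivalent:
\begin{enumerate}
\item $\Vsf$ is projective;
\item $\Tot(\Vsf|_U)$ is acyclic for every $U \subseteq S$;
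\item there are a set $B$ and subsets $\sigma(b) \subseteq S$ for $b \in B$ such that $\Vsf(T)$ has basis $\{ b \in B \mid \sigma(b) \subseteq T \}$, with the edges given by inclusions of bases.
\end{enumerate}
\end{lemma}

\begin{proof}
For $T \subseteq S$, let $\kappa[T]$ be the representation which is $\kappa$ on the supersets of $T$, with identity maps between them, and is zero elsewhere. It corepresents evaluation at $T$, so these representations are projective generators. Condition (3) says that $\Vsf$ is a sum of them, and hence implies (1).

The complex $\Tot(\kappa[T]|_U)$ is zero if $T \not\subseteq U$, is contractible if $T \subsetneq U$, and is $\kappa$ in degree zero if $T = U$. Thus (1) implies (2).

Assume (2). For each $T$, choose elements of $\Vsf(T)$ lifting a basis of $H_0 \Tot(\Vsf|_T)$. These define a map $\Vsf' \to \Vsf$ from a representation of the form (3), and by the previous paragraph $\Tot(\Vsf'|_U) \to \Tot(\Vsf|_U)$ is a quasi-isomorphism for every $U$. By induction on $|U|$, it is an isomorphism in positive chain degrees. It is then also an isomorphism in degree zero, where it is the map $\Vsf'(U) \to \Vsf(U)$.
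\end{proof}

\begin{notation}
For a free module $V$, we write $\Gamma^q(V) = (V^{\otimes q})^{\Sigma_q}$. Given a basis of $V$, the orbit sums form a basis of $\Gamma^q(V)$ indexed by multisets of $q$ basis elements. In particular, $\Gamma^q$ commutes with base change.
\end{notation}

\begin{definition}
Let $0 \leq h < n$. A representation $\Vsf$ of the $\{0, \ldots, n-1\}$-cube is \emph{projective in the directions $\geq h$} if for every $T_0 \subseteq \{0, \ldots, h-1\}$ the representation
\[
T \longmapsto \Vsf(T_0 \cup T)
\]
of the $\{h, \ldots, n-1\}$-cube is projective.
\end{definition}

\begin{proposition}
\label{prop:gamma}
Let $\Vsf$ be a representation over a field which is projective in the directions $\geq h$. Then $H_s \Tot(\Gamma^q \Vsf) = 0$ for all $s > h$ and $q \geq 1$.
\end{proposition}

\begin{proof}
Condition (3) of Lemma \ref{lem:projective} is preserved by $\Gamma^q$: to a multiset $\{b_1, \ldots, b_q\}$ we attach the subset $\sigma(b_1) \cup \cdots \cup \sigma(b_q)$. Hence $\Gamma^q \Vsf$ is again projective in the directions $\geq h$. Regard its total complex as a double complex, and take homology first in these directions. The result is concentrated at $T = \{h, \ldots, n-1\}$, and what remains is the total complex of an $h$-dimensional cube, which lies in degrees $0, \ldots, h$.
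\end{proof}

\begin{warning}
Acyclicity of $\Tot(\Vsf)$ alone does not pass to divided powers. The square formed by the two projections $\kappa^2 \to \kappa$, with zero at the terminal vertex, has exact total complex. After applying $\Gamma^2$, its total complex has nonzero homology in degree two.
\end{warning}

\subsection{A criterion for $n$-flatness}

We begin with the property of Definition \ref{def:nflat} which is relevant to Question \ref{q:johnson}. Note that $n$-flat modules are closed under shifts and direct sums, and that an $n$-flat module is $(n+1)$-flat.

\begin{lemma}
\label{lem:annihilator}
Let $M$ be $n$-flat, let $R$ be $\BP_*$ or a graded polynomial algebra over it, and let $r \in R$ be a homogeneous element not in $I_nR$. Then $r$ acts injectively on $R \otimes M$.
\end{lemma}

\begin{proof}
For $j < n$, the ring $R/I_jR$ is a domain in which $v_j$ is a prime element not dividing $r$. Hence $R/rR$ is $n$-regular. As $R$ is a domain, the kernel of $r$ on $R \otimes M$ is a quotient of $\Tor_1^{\BP_*}(R/rR, M) = 0$.
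\end{proof}

The next lemma is standard; compare \cite{JW75}.

\begin{lemma}
\label{lem:free}
Let $M$ be a bounded below $\BP_*\BP$-comodule with $I_h M = 0$. Then $v_h^{-1}M$ is free over $B_h = v_h^{-1}\BP_*/I_h$.
\end{lemma}

\begin{proof}
An element of lowest degree in a comodule is primitive. By transfinite induction, $M$ has a continuous exhaustive filtration whose quotients are shifts of comodules $\BP_*/J$, with $J \supseteq I_h$ an invariant ideal. If $J \neq I_h$, then $J/I_h$ contains a nonzero primitive of $\BP_*/I_h$. The ring of these primitives is $\Z_{(p)}$ for $h = 0$ and $\F_p[v_h]$ for $h > 0$ \cite[Theorem 4.3.2]{Ravenel}, so that $J$ contains a power of $v_h$. After inverting $v_h$, each quotient is therefore zero or free of rank one.
\end{proof}

The following criterion is a chromatic form of the acyclicity lemma of Peskine and Szpiro \cite{PS}. The descending induction is the one familiar from Landweber's exact functor theorem \cite{Landweber}.

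\begin{proposition}
\label{prop:criterion}
Let $C = (C_n \to \cdots \to C_0)$ be a complex of bounded below $\BP_*\BP$-comodules which are free as $\BP_*$-modules. Suppose that
\[
H_s(\kappa_h \otimes C) = 0 \qquad \text{for } 0 \leq h < n \text{ and } s > h.
\]
Then $C$ is acyclic and $H_0(C)$ is $n$-flat.
\end{proposition}

\begin{proof}
Let $h < n$. By Lemma \ref{lem:free}, the modules $H_s(B_h \otimes C) = v_h^{-1}H_s(C/I_hC)$ are free over $B_h$. The bounded complex of free modules $B_h \otimes C$ is thus chain homotopy equivalent to its homology. Base change to $\kappa_h$ shows that this homology vanishes for $s > h$. It follows that
\begin{equation}
\label{eq:local}
H_s(L' \otimes C) = 0 \qquad \text{for } s > h \text{ and every } B_h\text{-module } L'.
\end{equation}

Let $L$ be $n$-regular and put $L_h = L/I_hL$. We show by descending induction on $h \leq n$ that $H_s(L_h \otimes C) = 0$ for $s > h$. For $h = n$, this holds because $C$ has length $n$. For $h < n$, we have an exact sequence
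\[
0 \to L_h \xrightarrow{\ v_h\ } L_h \to L_{h+1} \to 0,
\]
so that the kernel of $v_h$ on $H_s(L_h \otimes C)$ is a quotient of $H_{s+1}(L_{h+1} \otimes C)$. If $s > h$, the latter vanishes by induction. Then $H_s(L_h \otimes C)$ embeds in $H_s(v_h^{-1}L_h \otimes C)$, which is zero by (\ref{eq:local}).

At $h = 0$ we find that $L \otimes C$ is acyclic. The case $L = \BP_*$ shows that $C$ is a free resolution of $H_0(C)$, and the general case then gives the vanishing of the $\Tor$-groups.
\end{proof}

\section{Wilson spaces}
\label{sec:wilson}

In this section we describe the spaces which will appear as the vertices of our cube. The material is due in essence to Wilson and Ravenel--Wilson, and we put it in the form needed for Proposition \ref{prop:gamma}.

\begin{notation}
For a spectrum $N$, we write $W(N)$ for the base point component of $\Omega^\infty N$. A spectrum is \emph{even} if it is $p$-local and its odd homotopy groups vanish.
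\end{notation}

\subsection{Primitives}

\begin{definition}
An even spectrum $N$ is \emph{Wilson} if $H_*(W(N); \Z_{(p)})$ is free and concentrated in even degrees. In this case we write
\[
\Hsf(N) = \rBP_*(W(N)).
\]
This is a free $\BP_*$-module on generators of positive even degree. Let $\Delta_q \colon \Hsf(N) \to \Hsf(N)^{\otimes q}$ be induced by the reduced diagonal $W(N) \to W(N)^{\wedge q}$, and put
\[
F_q(N) = \ker(\Delta_{q+1}), \qquad \Psf(N) = F_1(N).
\]
We say that $N$ is \emph{cofree} if the module of primitives $\Psf(N)$ is a direct summand of $\Hsf(N)$ and $\Delta_q(F_q(N)) = \Gamma^q \Psf(N)$ for all $q \geq 1$.
\end{definition}

\begin{remark}
\label{rem:cofree}
We have $F_0(N) = 0$, and the filtration is exhaustive for degree reasons. If $N$ is cofree, then $\Psf(N)$ is free, being projective and bounded below, and there are isomorphisms
\[
F_q(N)/F_{q-1}(N) \cong \Gamma^q \Psf(N).
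\]
All of these constructions are natural for pointed maps between the spaces $W(N)$. In particular, if $N$ is cofree and $N''$ is even with $W(N'')$ a pointed retract of $W(N)$, then $N''$ is cofree.
\end{remark}

\begin{lemma}
\label{lem:split}
Let $N' \to N \to N''$ be a cofibre sequence of even spectra with $N''$ Wilson. Then $W(N) \to W(N'')$ has a pointed section, and $W(N) \simeq W(N') \times W(N'')$. In particular, $N$ is Wilson if and only if $N'$ is, and in that case the sequence
\[
0 \to \Psf(N') \to \Psf(N) \to \Psf(N'') \to 0
\]
is exact.
\end{lemma}

\begin{proof}
The sequence is short exact on homotopy groups, so $W(N) \to W(N'')$ is a principal fibration with fibre $W(N')$. The obstructions to a section lie in the groups $H^{i+1}(W(N''); \pi_i N')$, which vanish for parity reasons. A section gives the product decomposition. Finally, the primitives in a tensor product of connected coalgebras are the direct sum of the primitives of the factors.
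\end{proof}

\begin{recollection}[The Hopf ring of $\BP$]
\label{rec:hopf}
We use the following results of Wilson \cite{Wilson1} and Ravenel--Wilson \cite[\S\S 3--5]{RW77}; for (2), see also \cite[\S 16]{BJW}.
\begin{enumerate}
\item For every even integer $k$, the ring $H_*(W(\Sigma^k\BP); \Z_{(p)})$ is polynomial on generators of even degree. Thus $\Sigma^k \BP$ is Wilson, and $\BP_*(\Omega^\infty\Sigma^k\BP)$ is the tensor product of a polynomial $\BP_*$-algebra with the group algebra of $\pi_{-k}\BP$.
\item Let $\QQ^k$ be the module of indecomposables of the augmented algebra $\BP_*(\Omega^\infty\Sigma^k\BP)$. The multiplication of $\BP$ makes
\[
\QQ = \bigoplus_{k \text{ even}} \QQ^k
\]
into a commutative algebra over $\BP_*[w_1, w_2, \ldots]$, where $w_j = [v_j] - [0] \in \QQ^{-|v_j|}$. As such, it is generated by elements $b_1, b_2, \ldots \in \QQ^2$, subject only to the relation
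\[
b(F_v(x,y)) = F_w(b(x), b(y)), \qquad b(x) = \textstyle\sum_{i \geq 1} b_i x^i.
\]
Here $F_v$ and $F_w$ are the $p$-typical formal group laws with parameters $v_j$ and $w_j$, respectively.
\end{enumerate}
We set $w_0 = p$. For each $j \geq 0$, the map $v_j \colon \Sigma^{k + |v_j|}\BP \to \Sigma^k \BP$ induces multiplication by $w_j$ on indecomposables.
\end{recollection}

The following is well-known, and is basic to the unstable Adams--Novikov spectral sequence of Bendersky, Curtis and Miller \cite{BCM}. We recall the argument.

\begin{lemma}
\label{lem:BP-cofree}
For every even $k$, the spectrum $\Sigma^k\BP$ is cofree, and the double homology suspension is an isomorphism $\QQ^{k-2} \cong \Psf(\Sigma^k \BP)$, raising internal degrees by two. Under these isomorphisms, the map induced by $v_j$ is multiplication by $w_j$.
\end{lemma}

\begin{proof}
Let $G = \Omega^\infty\Sigma^{k-2}\BP$, so that $B^2G = W(\Sigma^k\BP)$. By Recollection \ref{rec:hopf}(1), and since $\pi_0 G$ is a free $\Z_{(p)}$-module, the $E^2$-term of the bar spectral sequence
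\[
\Tor^{\BP_*(G)}(\BP_*, \BP_*) \Rightarrow \BP_*(BG)
\]
is the exterior algebra on the free module $\QQ^{k-2}$, placed in filtration one. The spectral sequence is multiplicative and hence collapses. Since $\BP_*(BG)$ is torsion-free, its odd classes square to zero, and so it is the exterior algebra on the suspension of $\QQ^{k-2}$.

The bar spectral sequence for $B^2G$ then has as its $E^2$-term the coalgebra $\bigoplus_q \Gamma^q(\QQ^{k-2})$. It is concentrated in even total degrees and collapses. Write $F'_q$ for the bar filtration of $\Hsf(\Sigma^k\BP)$, so that the double suspension identifies $\QQ^{k-2}$ with the direct summand $F'_1$. The bar filtration is compatible with the diagonal. Therefore $\Delta_{q+1}$ vanishes on $F'_q$, and $\Delta_q$ maps $F'_q/F'_{q-1}$ isomorphically onto $\Gamma^q(F'_1)$. It follows that $F'_q = F_q(\Sigma^k\BP)$, which proves the first claim. The second is naturality of the suspension.
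\end{proof}

\subsection{Quotients of $\BP$}

\begin{notation}
\label{not:quotients}
Fix positive integers $a_0, a_1, a_2, \ldots$, all but finitely many of which equal one. For $j \geq 0$ we put
\[
N_j = \bigotimes_{i \geq j} \BP/v_i^{a_i}, \qquad e_j = \sum_{i \geq j} (a_i - 1)|v_i|,
\]
where the infinite tensor product over $\BP$ is the colimit of the finite ones. Then $\pi_* N_j = \BP_*/(v_i^{a_i} \mid i \geq j)$. When all $a_i$ equal one, $N_j$ is $\BPn{j-1}$. For $j \geq 1$, we also put
\[
D_j = 2(1 + p + \cdots + p^{j-1}) = 2j + \sum_{0 \leq i < j} |v_i|.
\]
\end{notation}

\begin{recollection}[Wilson's splitting theorem]
\label{rec:wilson}
For $j \geq 1$ and $k \leq D_j$, the map
\[
\Omega^\infty\Sigma^k\BP \to \Omega^\infty\Sigma^k\BPn{j-1}
\]
admits a section \cite{Wilson2}, \cite[\S 22]{BJW}. By Whitehead's theorem, this depends only on the kernel of the surjection $\BP_* \to \BPn{j-1}_*$ and not on the model of $\BPn{j-1}$. In particular, $\Sigma^k\BPn{j-1}$ is Wilson for even $k \leq D_j$.
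\end{recollection}

\begin{proposition}
\label{prop:primitives}
Let $n \geq 1$ and let $k \leq D_n - e_n$ be even. Then $\Sigma^k N_n$ is Wilson and cofree, and the unit $\BP \to N_n$ induces an isomorphism
\[
\big( \QQ/(w_j^{a_j} \mid j \geq n) \big)^{k-2} \cong \Psf(\Sigma^k N_n).
\]
\end{proposition}

\begin{proof}
The module $\BP/v_i^{a_i}$ has a finite filtration with quotients $\Sigma^{c|v_i|}\BP/v_i$ for $0 \leq c < a_i$. Hence $\Sigma^k N_n$ has a finite filtration whose quotients are of the form $\Sigma^{k+d}\BPn{n-1}$, with $d$ even and $0 \leq d \leq e_n$. These are Wilson by Recollection \ref{rec:wilson}, and so $\Sigma^k N_n$ is Wilson by Lemma \ref{lem:split}. The unit is surjective on homotopy groups and thus has even fibre. By the same lemma, $W(\Sigma^k\BP) \to W(\Sigma^k N_n)$ has a section. It follows from Remark \ref{rem:cofree} and Lemma \ref{lem:BP-cofree} that $\Sigma^k N_n$ is cofree and that $\QQ^{k-2} \to \Psf(\Sigma^k N_n)$ is surjective.

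For each $j \geq n$ we have $k \leq D_j - e_j$, and also
\[
k + a_j|v_j| \leq D_j + |v_j| - e_{j+1} \leq D_{j+1} - e_{j+1}.
\]
The previous paragraph therefore applies to all three terms of the cofibre sequence
\[
\Sigma^{k + a_j|v_j|}N_{j+1} \xrightarrow{\ v_j^{a_j}\ } \Sigma^k N_{j+1} \longrightarrow \Sigma^k N_j.
\]
Let $K_j$ be the kernel of the surjection $\QQ^{k-2} \to \Psf(\Sigma^k N_j)$. The exact sequence of Lemma \ref{lem:split} gives
\[
K_j = K_{j+1} + w_j^{a_j} \, \QQ^{k - 2 + a_j|v_j|}.
\]
The connectivity of $\BP \to N_j$ tends to infinity with $j$, so in any fixed internal degree $K_j$ vanishes for $j$ large. Hence $K_n = \sum_{j \geq n} w_j^{a_j} \QQ^{k-2+a_j|v_j|}$.
\end{proof}

\section{The Johnson question}
\label{sec:johnson}

We now prove the results stated in the introduction. The main step is Theorem \ref{thm:factorization}, which establishes the unstable Adams condition for the finite quotients of $\BP$.

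\subsection{The Koszul cube}

We keep Notation \ref{not:quotients} and write $A = N_0$. The ring $\pi_*A$ is finite, with top degree $e_0$. We need the following elementary case of Gorenstein duality.

\begin{lemma}
\label{lem:selfdual}
There is an equivalence of spectra $\II A \simeq \Sigma^{-e_0}A$.
\end{lemma}

\begin{proof}
Choose an embedding $\lambda \colon \pi_{e_0}A \cong \Z/p^{a_0} \to \Q/\Z$. The monomial basis shows that $(y,z) \mapsto \lambda(yz)$ is a perfect pairing between $\pi_d A$ and $\pi_{e_0 - d}A$ for each $d$. It is enough to realize it by a map of spectra.

Let $u = v_j^{a_j}$. Multiplication by $u$ on the module $\BP/u$ vanishes on the bottom cell, and so is null because $\BP/u$ is even. It is then also null on $A \otimes_{\BP} M$ for every module $M$, so that
\[
A \otimes_{\BP} M \to A \otimes_{\BP} M \otimes_{\BP} \BP/u
\]
is split injective. Passing to the colimit, we see that $y \mapsto y \otimes 1$ is an injection $\pi_*A \to \pi_*(A \otimes_{\BP} A)$. Extend $\lambda$ along it and restrict the extension to $\pi_{e_0}(A \wedge A)$. This defines a map $A \to \Sigma^{e_0}\II A$. Since $\BP_* \to \pi_*A$ is onto, we have $y \otimes z = yz \otimes 1$, so the map induces the pairing above and is an equivalence.
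\end{proof}

\begin{construction}
\label{cnstr:cube}
Let $n \geq 1$ and $S = \{0, \ldots, n-1\}$. The \emph{Koszul cube} $\Ksf$ is the tensor product of the $n$ arrows
\[
v_j^{a_j} \colon \Sigma^{a_j|v_j|}\BP \to \BP, \qquad j \in S,
\]
with the module $\Sigma^{2n - e_0}N_n$. Its vertices are
\[
\Ksf(T) = \Sigma^{k_T}N_n, \qquad k_T = 2n - e_0 + \sum_{j \in S \smallsetminus T} a_j|v_j|.
\]
Its total cofibre is $\Sigma^{2n-e_0}A$, so by Lemma \ref{lem:selfdual} its total fibre is
\begin{equation}
\label{eq:tfib}
\tfib(\Ksf) \simeq \Sigma^{n - e_0}A \simeq \Sigma^n \II A.
\end{equation}
Each $k_T$ is even, and
\begin{equation}
\label{eq:range}
k_T \leq k_\varnothing = 2n + \sum_{j \in S}|v_j| - e_n = D_n - e_n.
\end{equation}
Proposition \ref{prop:primitives} thus applies at every vertex. We obtain representations $\Psf(\Ksf) \subseteq \Hsf(\Ksf)$ of the $S$-cube in free $\BP_*$-modules.
\end{construction}

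\begin{remark}
The identity $k_\varnothing = D_n - e_n$ holds whatever the exponents $a_j$. It is the point at which the degree in Johnson's question is matched with the range of Wilson's theorem.
\end{remark}

\begin{example}
Let $p = 2$, $n = 2$ and $a_j = 1$ for all $j$, so that $A = \mathrm{H}\F_2$. Then $W(\Ksf)$ is the $2$-localization of the square
\[
\begin{tikzcd}
BU\langle 6 \rangle \ar[r] \ar[d, "2"'] & BSU \ar[d, "2"] \\
BU\langle 6 \rangle \ar[r] & BSU,
\end{tikzcd}
\]
whose total fibre is $K(\Z/2, 2)$. The horizontal maps kill the bottom class in mod $2$ homology, so they are not split injective on $\BP$-homology. The next result implies that they become injective after base change to $\kappa_1$.
\end{example}

\begin{proposition}
\label{prop:cube-projective}
For $0 \leq h < n$, the representation $\kappa_h \otimes \Psf(\Ksf)$ is projective in the directions $\geq h$.
\end{proposition}

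\begin{proof}
Let $R = (\kappa_h \otimes \QQ)/(w_j^{a_j} \mid j \geq n)$, a ring graded by the upper index of $\QQ$. By Proposition \ref{prop:primitives} and Lemma \ref{lem:BP-cofree}, our representation takes the value $R^{k_T - 2}$ at $T$, and its edges in the direction $j$ are given by multiplication by $w_j^{a_j}$.

Fix $T_0 \subseteq \{0, \ldots, h-1\}$ and $U \subseteq \{h, \ldots, n-1\}$. The total complex of the face with vertices $T_0 \cup T$, for $T \subseteq U$, is a homogeneous summand of the Koszul complex of the elements $(w_j^{a_j})_{j \in U}$ of $R$. That complex is acyclic by Proposition \ref{prop:koszul}, and we conclude by Lemma \ref{lem:projective}.
\end{proof}

\subsection{The factorization theorem}

\begin{theorem}
\label{thm:factorization}
Let $n \geq 1$ and let $A$ be as above. There is a map of spectra $Z \to \Sigma^n \II A$ such that:
\begin{enumerate}
\item $\BP_*(Z)$ is $n$-flat and is concentrated in degrees at least $-n$;
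\item for every connected pointed space $X$, every map $\Sigma^\infty X \to \Sigma^n \II A$ lifts to $Z$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $Z = \tfib(\Sigma^\infty W(\Ksf))$. By (\ref{eq:tfib}), the counit $\Sigma^\infty W(\Ksf) \to \Ksf$ induces a map $Z \to \Sigma^n\II A$.

We first prove (2). Let $\Xsf$ be the cube of pointed spaces with $X$ at the initial vertex and a point at all others. A map $\Sigma^\infty X \to \tfib(\Ksf)$ is the same as a map of cubes $\Sigma^\infty \Xsf \to \Ksf$. Its adjoint $\Xsf \to \Omega^\infty\Ksf$ lands in $W(\Ksf)$, because $X$ is connected. The map of cubes therefore factors as
\[
\Sigma^\infty \Xsf \to \Sigma^\infty W(\Ksf) \to \Ksf,
\]
and taking total fibres gives the lift.

For (1), consider $C = \Tot(\Hsf(\Ksf))$. This is a complex of length $n$ of comodules which are free over $\BP_*$ and concentrated in positive internal degrees. By Remark \ref{rem:cofree}, it has an exhaustive increasing filtration with quotients $\Tot(\Gamma^q \Psf(\Ksf))$ for $q \geq 1$. These consist of free modules, so that $\kappa_h \otimes C$ has an exhaustive filtration with quotients
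\[
\Tot\big(\Gamma^q(\kappa_h \otimes \Psf(\Ksf))\big).
\]
Propositions \ref{prop:cube-projective} and \ref{prop:gamma} show that $H_s(\kappa_h \otimes C) = 0$ for $0 \leq h < n$ and $s > h$. By Proposition \ref{prop:criterion}, the complex $C$ is acyclic and $H_0(C)$ is $n$-flat.

The total cofibre $\Sigma^n Z$ of $\Sigma^\infty W(\Ksf)$ has a finite filtration by the distance from the terminal vertex. The associated spectral sequence in $\BP$-homology has $E^1$-term $C$, and so its $E^2$-term is concentrated in filtration zero. Hence $\BP_*(\Sigma^n Z) \cong H_0(C)$ as $\BP_*$-modules, which proves (1).
\end{proof}

\begin{theorem}
\label{thm:embedding}
For every finite complex $X$ and every $n \geq 0$ there is a map of spectra $\Sigma^\infty_+X \to Z$ such that:
\begin{enumerate}
\item $\BP_*(Z)$ is $n$-flat and is concentrated in degrees at least $-n$;
\item $\BP_d(X) \to \BP_d(Z)$ is injective for all $d \leq n$.
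\end{enumerate}
\end{theorem}

\begin{proof}
The rationalization of $\Sigma^\infty_+X$ has flat homology $\BP_* \otimes_{\Z} H_*(X; \Q)$, and it detects all classes of infinite order. The groups $\BP_d(X)$ are finitely generated over $\Z_{(p)}$, so only finitely many nonzero torsion classes have degree $d \leq n$. Since (1) is preserved by finite sums, it is enough to detect one such class $x$ by a map to a spectrum satisfying (1).

The spectrum $\Sigma^\infty_+ X$ splits as a sum of copies of the sphere and the reduced suspension spectra of the components of $X$. As $\BP_*$ is torsion-free, we may assume that $X$ is connected and pointed and that $x \in \rBP_d(X)$. In particular, $d \geq 1$.

Choose $a_0$ such that $x$ is not divisible by $p^{a_0}$, so that $x$ is nonzero in $\BP/p^{a_0}$-homology. For $j \geq 1$, let $a_j$ be the least integer with $a_j|v_j| > d$. The fibre of $\BP/p^{a_0} \to A$ then has homotopy only in degrees greater than $d$, and so $x$ remains nonzero in $A_d(\Sigma^\infty X)$. Choose a homomorphism $\varphi \colon A_d(\Sigma^\infty X) \to \Q/\Z$ which does not vanish on the image of $x$, and let
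\[
f \colon \Sigma^\infty X \to \Sigma^d \II A
\]
be the corresponding map. By naturality, $\varphi$ factors through $A_d(f)$. Hence $f_*(x) \in \BP_d(\Sigma^d\II A)$ is nonzero. By Theorem \ref{thm:factorization}, the map $f$ factors through a spectrum whose homology is $d$-flat and concentrated in degrees at least $-d$. This spectrum satisfies (1) and detects $x$.
\end{proof}

\subsection{Consequences}

\begin{theorem}
\label{thm:johnson}
Let $X$ be a space and let $x \in \BP_n(X)$ be nonzero. Then the annihilator of $x$ is contained in $I_n$.
\end{theorem}

\begin{proof}
The annihilator is a homogeneous ideal, so suppose that $rx = 0$ with $r$ homogeneous. We may assume that $X$ is a CW complex. Both $x$ and the relation $rx = 0$ come from a finite subcomplex, so we may also assume that $X$ is finite. By Theorem \ref{thm:embedding}, the class $x$ has nonzero image under a $\BP_*$-linear map to an $n$-flat module. Lemma \ref{lem:annihilator} then gives $r \in I_n$.
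\end{proof}

\begin{warning}
The analogous statement for $\BP/p$ is false. If $z \in \BP_1(B\Z/p)$ is the generator, then the relation given by the $p$-series shows that $v_1z$ is divisible by $p$. Thus the image of $z$ in $(\BP/p)_1(B\Z/p)$ is nonzero and is killed by $v_1$. In the proof above, the quotient $A$ is used only to detect a class, and annihilators are always computed in $\BP$-homology.
\end{warning}

\begin{corollary}
\label{cor:En}
Let $E(n) = v_n^{-1}\BPn{n}$. For every space $X$ and every $d \leq n$, the map $\BP_d(X) \to E(n)_d(X)$ is injective.
\end{corollary}

\begin{proof}
We may assume that $X$ is a finite complex. Let $Z$ be as in Theorem \ref{thm:embedding} and put $M = \BP_*(Z)$. By Landweber exactness \cite{Landweber}, we have $E(n)_*(Z) = E(n)_* \otimes M$. It is therefore enough to show that
\[
M \to \BPn{n}_* \otimes M \to v_n^{-1}\BPn{n}_* \otimes M
\]
is injective in degrees at most $n$. The first map is bijective in these degrees, because $M$ is concentrated in degrees at least $-n$ and $2n < |v_{n+1}|$. For the second, the kernel of $v_n$ on $\BPn{n}_* \otimes M$ is a quotient of $\Tor_1^{\BP_*}(\BPn{n}_*/v_n, M)$. This vanishes, since $\BPn{n}_*/v_n$ is $n$-regular.
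\end{proof}

\begin{remark}
The last step is modelled on the criterion of Johnson and Wilson \cite{JW73}, which relates the projective dimension of $\BP$-homology to the $v_n$-torsion in $\BPn{n}$-homology.
\end{remark}

We finish with the corresponding statement for complex bordism. Quillen's splitting makes $\MU_{(p)*}$ a polynomial algebra over $\BP_*$, and gives a natural isomorphism $\MU_*(X)_{(p)} \cong \MU_{(p)*} \otimes \BP_*(X)$; see \cite[\S 4.1]{Ravenel}. We write $I(p,n) \subseteq \MU_*$ for the preimage of $I_n\MU_{(p)*}$.

\begin{corollary}
\label{cor:MU}
Let $X$ be a space and let $x \in \MU_n(X)$ be nonzero after localization at $p$. Then the annihilator of $x$ is contained in $I(p,n)$.
\end{corollary}

\begin{proof}
As before, we may assume that $X$ is finite, and we take $Z$ as in Theorem \ref{thm:embedding}. The ring $R = \MU_{(p)*}$ is free over $\BP_*$ on elements of nonnegative degree, so $R \otimes \BP_*(X) \to R \otimes \BP_*(Z)$ is injective in degree $n$. Now apply Lemma \ref{lem:annihilator}.
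\end{proof}

In geometric terms, suppose that $N^n \to X$ is a closed stably complex singular manifold which does not bound. If $M$ is a closed stably complex manifold such that the composite $M \times N \to N \to X$ bounds, then $[M] \in I(p,n)$ for some prime $p$. When $N$ is the standard torus in $(B\Z/p)^n$, the prime is the given one, and this is the conjecture of Conner and Floyd.

\appendix

\section{Homomorphisms of formal groups}
\label{sec:appendix}

In this appendix we prove the regularity statement used in Proposition \ref{prop:cube-projective}. Fix $h \geq 0$, and let $F$ be the $p$-typical formal group law over $\kappa = \kappa_h$ classified by $\BP_* \to \kappa$. Let $\QQ_\kappa$ be the $\kappa[w_1, w_2, \ldots]$-algebra representing pairs which consist of a $p$-typical law $F'$, with Hazewinkel parameters $w_j$, and a homomorphism $\phi \colon F \to F'$. By Recollection \ref{rec:hopf}(2), this is the ring $\kappa_h \otimes \QQ$. As before, $w_0 = p$ and the $a_j$ are positive integers.

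\begin{proposition}
\label{prop:koszul}
Let $n > h$ and $U \subseteq \{h, \ldots, n-1\}$. Then the Koszul complex of the elements $(w_j^{a_j})_{j \in U}$ of the ring $\QQ_\kappa/(w_j^{a_j} \mid j \geq n)$ is acyclic.
\end{proposition}

Suppose first that $h = 0$. A homomorphism of formal groups over a $\Q$-algebra is uniquely determined by its linear coefficient, which is arbitrary. Thus $\QQ_\kappa$ is a polynomial ring over $\Q[w_1, w_2, \ldots]$, and $w_0$ is a unit, so the proposition holds. From now on we assume that $h \geq 1$.

\begin{construction}
\label{cnstr:relations}
We recall two facts from Cartier theory over $\Z_{(p)}$-algebras \cite[\S\S 16, 27]{Hazewinkel}. Passing to the module of $p$-typical curves is fully faithful. For a $p$-typical law, this module is generated by the curve $\gamma(x) = x$, subject to the single relation which expands the Frobenius of $\gamma$ in powers of the Verschiebung. The Verschiebung is injective, and in characteristic $p$ its composite with the Frobenius is $p$. Over a $\kappa$-algebra, the relation is therefore equivalent to the formula $[p]_F(x) = \sum^F_{l \geq 1} v_lx^{p^l}$.

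It follows that homomorphisms $F \to F'$ are exactly the series
\[
\phi(x) = \sum\nolimits^{F'}_{i \geq 0} t_ix^{p^i}
\qquad \text{such that} \qquad
[p]_{F'}(\phi(x)) = \sum\nolimits^{F'}_{l \geq 1}\phi(v_lx^{p^l}).
\]
The difference of the two sides is a $p$-typical curve in $F'$, so we may define polynomials $r_j$ by
\begin{equation}
\label{eq:relations}
\sum\nolimits^{F'}_{j \geq 1} r_jx^{p^j}
= \Big( \sum\nolimits^{F'}_{i \geq 0,\, l \geq 1} w_l\,t_i^{p^l}x^{p^{i+l}} \Big)
-_{F'}
\Big( \sum\nolimits^{F'}_{i \geq 0,\, l \geq 1} v_l^{p^i}t_i\,x^{p^{i+l}} \Big).
\end{equation}
Then $r_j \in \kappa[w_1, \ldots, w_j, t_0, \ldots, t_{j-1}]$ and
\[
\QQ_\kappa \cong \kappa[w_1, w_2, \ldots, t_0, t_1, \ldots]/(r_1, r_2, \ldots).
\]
\end{construction}

The analogous relations for the additive law, which govern mod $p$ homology, were shown to form a regular sequence in \cite{RW77}. The next lemma says that for a law of height $h$, one can append any of the elements $w_h, w_{h+1}, \ldots$ to the sequence.

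\begin{lemma}
\label{lem:dimension}
Let $m \geq h$ and $J \subseteq \{h, \ldots, m\}$. Then the Koszul complex of the elements $r_1, \ldots, r_m$ and $(w_j^{a_j})_{j \in J}$ of the ring
\[
R_m = \kappa[w_1, \ldots, w_m, t_0, \ldots, t_{m-1}]
\]
is acyclic.
\end{lemma}

\begin{proof}
The ring $R_m$ is polynomial of dimension $2m$, and we have $m + |J|$ elements. Since it is Cohen--Macaulay, it is enough to show that their common zero locus over an algebraic closure of $\kappa$ has dimension at most $m - |J|$; see \cite[\S\S 16--17]{Matsumura}.

Stratify this locus by the least index $\mu \geq 1$ for which $(v_\mu, w_\mu) \neq (0,0)$. This is the smaller of the heights of $F$ and $F'$, so that $\mu \leq h$. On the stratum indexed by $\mu$, the coordinates $w_1, \ldots, w_{\mu-1}$ vanish, as do the $w_j$ with $j \in J$. These two sets of coordinates are disjoint. Hence the image of the stratum in the space of the $w_j$ has dimension at most
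\[
m - |J| - (\mu - 1).
\]

Fix a point of this image. Only terms with $l \geq \mu$ occur on the right hand side of (\ref{eq:relations}). For $j \geq \mu$, those of degree at most $p^j$ in $x$ involve only $t_0, \ldots, t_{j-\mu}$. Among them, the variable $t_{j-\mu}$ appears only in the two terms with $(i,l) = (j - \mu, \mu)$, and these have degree exactly $p^j$. Therefore
\[
r_j = w_\mu\, t_{j-\mu}^{p^\mu} - v_\mu^{p^{j-\mu}}\, t_{j-\mu} + g_j(t_0, \ldots, t_{j-\mu-1})
\]
for some polynomial $g_j$. For any values of the earlier variables, this is a nonconstant polynomial in $t_{j-\mu}$. The equations $r_\mu = \cdots = r_m = 0$ thus leave only finitely many possibilities for $(t_0, \ldots, t_{m-\mu})$. There are $\mu - 1$ remaining variables, so the fibre has dimension at most $\mu - 1$. Adding the two bounds, the stratum has dimension at most $m - |J|$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:koszul}]
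For $m \geq n$, let
\[
\overline{R}_m = R_m/(r_1, \ldots, r_m, w_n^{a_n}, \ldots, w_m^{a_m}).
\]
By Lemma \ref{lem:dimension} with $J = \{n, \ldots, m\}$, the Koszul complex of the displayed generators is a resolution of $\overline{R}_m$. It follows that the Koszul complex of $(w_j^{a_j})_{j \in U}$ on $\overline{R}_m$ is quasi-isomorphic to the complex of Lemma \ref{lem:dimension} for $J = U \cup \{n, \ldots, m\}$, and so is acyclic. By Construction \ref{cnstr:relations}, the ring in the statement is the filtered colimit of the $\overline{R}_m$. Homology commutes with filtered colimits, which completes the proof.
\end{proof}

\end{document}
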